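# Pure point spectrum for the Hodge Laplacian under positive Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract**

In every sufficiently large dimension we construct a complete open manifold of positive Ricci curvature whose Hodge Laplacian has an orthonormal basis of eigenforms in every degree, including degree zero. The eigenvalues are dense in $[0,\infty)$, and there are no scattering states at all. For any prescribed $\nu<1$, the curvature is $O(r^{-2\nu})$ and the injectivity radius grows at least like $r^\nu$. For $\nu=1$, a theorem of Donnelly excludes even a single eigenfunction. In every dimension $m\geqslant5$ the construction gives such a manifold without absolutely continuous spectrum in any degree. The proof combines a mirror made of positive Ricci curvature, compactly supported approximate solutions, and spectral averaging over conformal perturbations.

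## 1 Introduction

Consider a complete open Riemannian manifold $(M,g)$ of dimension $m$, with Hodge Laplacian $\Delta_g^{(k)}\leqslant0$ on $k$-forms. The square-integrable forms split into a pure point, a singular continuous and an absolutely continuous part. States in the first part stay localised for all times. States in the last part leave every compact set and are the subject of scattering theory. One would like to read off this decomposition from the geometry.

Scattering theory does so by comparing two metrics. Integral criteria for the equality of their absolutely continuous spectra on functions are due to Müller & Salomonsen [MS07], Hempel, Post & Weder [HPW14] and Güneysu & Thalmaier [GT20]. The last of these needs only lower Ricci bounds and volumes of balls. Differential forms were considered by Bei, Güneysu & Müller [BGM17] and by Baumgarth [Bau22]. Such results transfer absolutely continuous spectrum from a model which is already known to have some.

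Without a model, the basic case is $\mathrm{Ric}\geqslant0$. Here the spectrum on functions is $[0,\infty)$ by Wang [Wan97], see also [LZ11], and Charalambous & Lu [CL18] obtained corresponding results on forms. Less is known about the spectral type, cf. the survey [Don10]. Escobar & Freire [EF92] excluded eigenvalues for certain manifolds of nonnegative sectional curvature. Donnelly [Don99] excluded them under $\mathrm{Ric}\geqslant0$, Euclidean volume growth and quadratic curvature decay. In the other direction, the spectrum can be discrete if the curvature tends to $-\infty$ [DL79], and Jitomirskaya & Liu [JL19] embedded dense sets of eigenvalues by means of oscillating curvature.

*Does nonnegative Ricci curvature, perhaps together with decay of the curvature, force the existence of scattering states in at least one degree?*

We show that it does not even force a continuous spectral component. Below, $r$ is the distance from a fixed compact set and $\mathsf R$ is the curvature tensor.

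**Main result.** *For every $\nu\in(0,1)$ there is $m_0$ such that, in each dimension $m\geqslant m_0$, there is a complete open manifold $(M,h)$ with*

$$\mathrm{Ric}>0,\qquad |\nabla^i\mathsf R|\leqslant C_i(1+r)^{-(2+i)\nu}\quad(i\geqslant0),\qquad \mathrm{inj}\geqslant c(1+r)^\nu, \tag{1.1}$$

*on which $-\Delta_h^{(k)}$ has an orthonormal basis of eigenforms for every $0\leqslant k\leqslant m$. In each degree the eigenvalues are dense in $[0,\infty)$.*

*In each dimension $m\geqslant5$ there is a complete open manifold satisfying (1.1) whose Hodge Laplacian has no absolutely continuous spectrum in any degree.*

The range of $\nu$ in the first statement is optimal, since (1.1) with $\nu=1$ implies the hypotheses of [Don99]. We do not know of an earlier complete open manifold with $\mathrm{Ric}\geqslant0$ and an orthonormal basis of eigenfunctions.

Our strategy is to surround a compact piece of $M$ by an almost perfect mirror, and to repeat this at larger and larger scales. The mirror has three parts. A *lens* slowly turns all outgoing geodesics, except those in a tiny set of directions, into a narrow beam. A *junction* refocuses this beam exactly towards a second cone point. There a second lens and a smooth *cap* send it back. Waves from the compact piece thus behave as if they lived on a closed manifold, up to an error which is a large negative power of the scale when $m$ is large.

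The closest earlier work is the disproof of Simon's $L^2$ conjecture by Becker & Yang [BY26]. They obtain pure point spectrum for Schrödinger operators on $\mathbb R^d$ from concentrating lenses, reflectors, compactly supported approximate solutions and spectral averaging. Our argument has the same architecture. Their reflectors are potential barriers oscillating at the scale of the wavelength, which (1.1) rules out. The new ingredients are the geometric mirror and its analysis on forms.

Several further tools are borrowed. Gaining Ricci curvature from a slowly growing sphere factor is a standard device, cf. [HNW25]. So is the cut-off argument in Lemma 3.2, cf. [Wra02; BH22]. Spectral averaging goes back to [SW86; CH94].

Section 2 fixes the notation. In Section 3 we construct the metric and prove the resolvent estimates. The main results are stated in Section 4 and proved in Section 5. Section 6 contains applications, and Appendix A the spectral averaging lemma.

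## 2 Setting & Notation

All forms are complex. On a complete manifold we write $\mathbf D=\mathbf d+\boldsymbol\delta$ and $\Delta=-\mathbf D^2=\bigoplus_k\Delta^{(k)}$ for the self-adjoint realisations. The $\mathsf L^2$-norm is $\|\cdot\|$, and inner products are linear in the second variable.

*Bounded geometry* means a positive injectivity radius and bounds on all $\nabla^i\mathsf R$. It gives the local elliptic estimates

$$|u(x)|^2\leqslant C\sum_{i\leqslant m}\|\Delta^iu\|^2_{\mathsf L^2(\mathsf B(x,1))},\qquad \|\nabla u\|_{\mathsf L^2(A)}\leqslant C\big(\|u\|_{\mathsf L^2(A^1)}+\|\Delta u\|_{\mathsf L^2(A^1)}\big), \tag{2.1}$$

where $A^1$ is the $1$-neighbourhood of $A$.

Fix $m\geqslant5$ and $\gamma\in[19/20,1)$ with $\gamma^2\geqslant\nu$. Set

$$n:=\Big\lfloor\frac{m-1}2\Big\rfloor,\qquad q:=m-1-n,\qquad \alpha:=\frac{q-1}{q-1+n\gamma},\qquad \beta:=\alpha\gamma(m-2).$$

Then $2\leqslant n\leqslant q\leqslant n+1$, $\ 1/3\leqslant\alpha<1$, $\ 0<\beta<q-1$ and $n\alpha\gamma=(q-1)(1-\alpha)$.

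A *pair* $(b,f)$ on a $(q+1)$-manifold $B$ consists of a metric $b$ and a function $f>0$. It defines the warped product $b+f^2g_{\mathbb S^n}$ on $B\times\mathbb S^n$. By [Bes87, 9.106], the Ricci tensor of this metric has no mixed part. Its horizontal part and its vertical eigenvalue are

$$\mathrm{Ric}^f:=\mathrm{Ric}_b-n\frac{\mathrm{Hess}_bf}{f}\qquad\text{and}\qquad (n-1)\frac{1-|\mathbf df|^2}{f^2}-\frac{\Delta_bf}f . \tag{2.2}$$

We call the pair *positive* if $\mathrm{Ric}^f>0$. *Rescaling by* $\Lambda>0$ means passing to $(\Lambda^2b,\Lambda^\gamma f)$, which preserves positivity.

Suppose that $b=\mathrm dt^2+\mathrm e^{2v(t,y)}g_{\mathbb S^q}$, that each slice is a round sphere of radius $\rho(t)$, and that $f=\rho^\gamma$. For a unit vector $Y$ tangent to a slice, the Riccati, Codazzi and Gauss equations give

$$\begin{gathered}\mathrm{Ric}^f(\partial_t,\partial_t)=-q(v''+v'^2)-nf''/f,\qquad \mathrm{Ric}^f(\partial_t,Y)=-(q-1)Y(v'),\\ \mathrm{Ric}^f(Y,Y)=(q-1)\rho^{-2}-v''-qv'^2-nv'f'/f .\end{gathered} \tag{2.3}$$

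If $\mathrm e^v=\rho$, the radial and tangential eigenvalues are therefore

$$-(q+n\gamma)\frac{\rho''}\rho+n\gamma(1-\gamma)\frac{\rho'^2}{\rho^2}\qquad\text{and}\qquad-\frac{\rho''}\rho+\frac{q-1}{\rho^2}\Big(1-\frac{\rho'^2}\alpha\Big). \tag{2.4}$$

The *standard cone* is the case $\rho=\alpha t$. It is invariant under rescaling, and its eigenvalues are $n\gamma(1-\gamma)t^{-2}$ and $n\gamma\alpha^{-1}t^{-2}$.

Let $x_\pm\in\mathbb S^q\subset\mathbb R^{q+1}$ be the two poles and $\vartheta$ the spherical distance from $x_+$. Everything below will be invariant under $G:=\mathrm O(q)\times\mathrm O(n+1)$, where $\mathrm O(q)$ fixes $x_\pm$ and $\mathrm O(n+1)$ acts on $\mathbb S^n$. A *sector* is an isotypic component for the action of $G$ on forms. There are countably many sectors, and they reduce $\mathbf D$.

The Hodge Laplacian of a round sphere is the Casimir operator of its rotation group [IT78]. Hence a given sector involves only a finite-dimensional space of forms on $\mathbb S^n$.

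The next lemma shows that, within a sector, states are counted by the size of the orbit space. This will keep our exponents independent of $m$.

**Lemma 2.1.** *Let $G$ act isometrically on a manifold of bounded geometry, and let $\mathsf E=1_{[0,a]}(-\Delta)$ on a fixed sector. If $A$ is covered by the $1$-neighbourhoods of $N$ orbits, then $\|1_A\mathsf E\|_{\mathrm{HS}}^2\leqslant CN$. The constant depends only on $a$, the sector and the bounds on the geometry.*

**Proof.** We may assume that $A$ is the $1$-neighbourhood of one orbit. Fix $x\in A$, and let $\kappa$ be the normalised Haar measure of $\{\mathsf g\in G:\mathrm{dist}(\mathsf gx,x)<2\}$.

For $u\in\operatorname{ran}\mathsf E$, the character formula for the isotypic projection gives $|u(x)|^2\leqslant C\int_G|u(\mathsf gx)|^2\mathrm d\mathsf g$. For every $y$, the set $\{\mathsf g:\mathrm{dist}(\mathsf gx,y)<1\}$ has measure at most $\kappa$. So (2.1) yields $|u(x)|^2\leqslant C\kappa\|u\|^2$.

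For $y\in A$, the set $\{\mathsf g:\mathrm{dist}(\mathsf gx,y)<4\}$ has measure at least $\kappa$. Integration over $y$ gives $\kappa\operatorname{vol}A\leqslant\operatorname{vol}\mathsf B(x,4)\leqslant C$. Thus the kernel of $\mathsf E$ has trace at most $C/\operatorname{vol}A$ on the diagonal over $A$. ■

## 3 Mirrors & Resolvent Estimates

### 3.1 Cap, junction and lens

**Lemma 3.1.** *Let $F>0$ be smooth with $\Delta F<0$ on an open subset of Euclidean $\mathbb R^{q+1}$, and let $S:=F^{-1/\beta}$. Then the pair $(S^{2\alpha-2}\mathrm dx^2,S^{\alpha\gamma})$ is positive. For $F=|x|^{-\beta}$ it is the standard cone, with $\alpha t=|x|^\alpha$.*

**Proof.** Put $V=(1-\alpha)\log S$, so that $b=\mathrm e^{-2V}\mathrm dx^2$ and $n\log f=(q-1)V$. With Euclidean derivatives on the right, the conformal change formulae [Bes87, 1.159] read

$$\begin{aligned}\mathrm{Ric}_b&=(q-1)\big(\nabla^2V+\mathbf dV\otimes\mathbf dV-|\mathbf dV|^2\mathrm dx^2\big)+(\Delta V)\,\mathrm dx^2,\\ n\,\mathrm{Hess}_bf/f&=(q-1)\big(\nabla^2V+(2+\tfrac{q-1}n)\,\mathbf dV\otimes\mathbf dV-|\mathbf dV|^2\mathrm dx^2\big).\end{aligned}$$

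Hence

$$\mathrm{Ric}^f=(1-\alpha)\big((\Delta\log S)\,\mathrm dx^2-\beta\,\mathbf d\log S\otimes\mathbf d\log S\big)\geqslant-\frac{1-\alpha}\beta\,\frac{\Delta F}F\,\mathrm dx^2 .\qquad■$$

Since $0<\beta<q-1$, a function $a(x)|x|^{-\beta}$ with $a>0$ is strictly superharmonic wherever $|x||\nabla\log a|+|x|^2|\nabla^2\log a|$ is small enough. Suppose that this quantity tends to $0$, and $a$ to a positive constant, as $x\to\infty$. Choose a cut-off $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For small $\varepsilon>0$, replacing $a$ by $a^{\chi(\varepsilon\log|x|)}$ preserves strict superharmonicity and makes the end exactly standard. The same works at $x=0$, with $-\log|x|$. We call this *straightening* an end.

Straightening $F=(1+|x|^2)^{-\beta/2}$ and rescaling gives a rotationally symmetric positive pair on $\mathbb R^{q+1}$ which is the standard cone for $t\geqslant1/2$. Rescaled by $L$ and cut off at $t=L$, it is the *cap of size* $L$.

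**Lemma 3.2** (Junction). *There is an $\mathrm O(q)$-invariant positive pair on $\mathbb R^{q+1}\setminus\{x_+,x_-\}$ which is a standard cone near $x_+$, $x_-$ and $\infty$, and has the following property. There are $t_0,\vartheta_0\in(0,1/4)$ and a smooth $\rho_1>0$ on $(0,1)$, with $\rho_1(t)=\rho_1(1-t)=\alpha t$ for $t\leqslant2t_0$, such that*

$$\Omega:=\{(t,y)\in(0,1)\times\mathbb S^q:\ \min(t,1-t)<2t_0\ \text{ or }\ \vartheta(y)>\pi-2\vartheta_0\},$$

*with the pair $(\mathrm dt^2+\rho_1^2g_{\mathbb S^q},\rho_1^\gamma)$, embeds equivariantly into it as a pair. The two tips of $\Omega$ are mapped onto punctured neighbourhoods of $x_\pm$.*

**Proof.** We divide the proof into two steps.

**1°** Let $F=r_+^{-\beta}+r_-^{-\beta}$, where $r_\pm=|x-x_\pm|$. Let a dot denote the Euclidean derivative along the segment from $x_+$ to $x_-$. There

$$\ddot S=-(1+\beta)S^{1+2\beta}(r_+r_-)^{-\beta}(r_+^{-1}+r_-^{-1})^2<0,$$

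and $\dot S$ decreases from $1$ to $-1$. Straighten the three ends, and call the resulting pair $(b_0,f_0)$. On the parts of the segment where $S$ has been changed, $|\dot S|-1$ and $S\ddot S$ are as small as we wish.

The segment is a geodesic by symmetry, and it has finite length. Let $t$ be its arc length and $\rho_1:=S^\alpha$. Then

$$\rho_1'=\alpha\dot S,\qquad\rho_1\rho_1''=\alpha S\ddot S .$$

By (2.4), the pair $(b_1,f_1):=(\mathrm dt^2+\rho_1^2g_{\mathbb S^q},\rho_1^\gamma)$ is positive. It is standard near both tips, and $f_1=f_0$ as functions of $t$. Rescale both pairs so that the length is $1$.

**2°** Use Fermi coordinates $(t,z)$ along the segment for $b_0$, and along the meridian $\vartheta=\pi$ for $b_1$. Both curves are geodesics and both pairs are $\mathrm O(q)$-invariant. So the pairs agree up to $O(|z|^2)$. For $t$ near $0$ or $1$ they coincide, so only a compact range of $t$ matters.

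Choose a radial cut-off $0\leqslant\chi(z)\leqslant1$ which equals $1$ near $0$, vanishes for $|z|\geqslant\varepsilon$, and satisfies $|z||\nabla\chi|+|z|^2|\nabla^2\chi|\leqslant\varepsilon$. A slowly varying function of $\log|z|$ will do. Replace $(b_0,f_0)$ by $(1-\chi)(b_0,f_0)+\chi(b_1,f_1)$.

This changes the $1$-jet by $O(\varepsilon)$. The new second derivatives are the convex combination of the two old ones up to $O(\varepsilon)$. Since $\mathrm{Ric}^f$ is affine in the second derivatives, the new pair is positive for small $\varepsilon$. It equals $(b_1,f_1)$ near the segment and near the tips, hence on $\Omega$ for small $t_0$ and $\vartheta_0$. ■

For $\mu\geqslant0$, let $\Phi_\mu$ be the conformal map of $\mathbb S^q$ which moves $\vartheta$ along meridians to $\tilde\vartheta$, where $\tan(\tilde\vartheta/2)=\mathrm e^\mu\tan(\vartheta/2)$. Then

$$\Phi_\mu^*g_{\mathbb S^q}=\mathrm e^{2w}g_{\mathbb S^q},\qquad \mathrm e^{-w}=J:=\cosh\mu-\cos\vartheta\sinh\mu .$$

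Given a function $\mu(t)$, the *lens* is the pair $(\mathrm dt^2+(\alpha t)^2\mathrm e^{2w}g_{\mathbb S^q},(\alpha t)^\gamma)$. In the coordinates $(t,\Phi_{\mu(t)}y)$ its metric is

$$\mathrm dt^2+(\alpha t)^2\big((\mathrm d\tilde\vartheta-\mu'\sin\tilde\vartheta\,\mathrm dt)^2+\sin^2\tilde\vartheta\,g_{\mathbb S^{q-1}}\big). \tag{3.1}$$

In particular, it is a standard cone wherever $\mu$ is constant.

**Lemma 3.3** (Lens). *There is $\delta>0$, depending on $\gamma$ but not on $m$, such that $|t\mu'|,|t^2\mu''|\leqslant\delta$ implies $\mathrm{Ric}^f\geqslant\frac12n\gamma(1-\gamma)t^{-2}$.*

**Proof.** We have $\partial_\mu w=\cos\tilde\vartheta$ and $\partial_\mu^2w=-\sin^2\tilde\vartheta$. So $v=\log(\alpha t)+w$ satisfies, for $\delta\leqslant1$,

$$|tv'-1|\leqslant\delta,\qquad|t^2v''+1|\leqslant2\delta,\qquad t^2|Y(v')|\leqslant\delta/\alpha\leqslant3\delta .$$

By (2.3), $t^2\mathrm{Ric}^f$ differs from its value on the standard cone by at most $Cn\delta$, with an absolute constant $C$. ■

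### 3.2 The metric

Fix a smooth $\zeta:\mathbb R\to[0,1]$ which is $0$ on $(-\infty,\gamma]$ and $1$ on $[(1+\gamma)/2,\infty)$. For an integer $p\geqslant1000$ and large $R$, put

$$T:=R^p,\qquad L:=T^\gamma,\qquad\mu(t):=10\log R\cdot\zeta\Big(\frac{\log t}{\log T}\Big). \tag{3.2}$$

Then $\mu=0$ for $t\leqslant L$, and $\mu=\mu_*:=10\log R$ for $t\geqslant t_0T/2$. Moreover $|t^i\mu^{(i)}|\leqslant C(i,\gamma)/p$ for $i\geqslant1$. We fix $p$ so large that Lemma 3.3 applies. **This choice of $p$ does not depend on $m$.** Let $C_0\geqslant1$ be such that the infinite end of the junction is standard for $t\geqslant C_0/2$.

We define balls $B_1\subset B_2\subset\cdots$ with positive pairs, each ending in the standard cone at $t=R_j$. Let $B_1$ be the cap of a large size $R_1$. Given $B_j$, use (3.2) with $R=R_j$ and proceed as follows.

- Attach the lens over $[R,t_0T]$ to $B_j$.
- Attach the lens over $[L,t_0T]$ to a cap of size $L$.
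- Rescale the junction by $T$. Remove its two tips up to distance $t_0T$, and its infinite end beyond $R_{j+1}:=C_0T$.
- Glue the first two pieces into the two holes by $\Phi_{\mu_*}$, in the coordinates of $\Omega$.

The result is $B_{j+1}$. By (3.1) it is a ball with a smooth positive pair. Let $K_j:=B_j\times\mathbb S^n$ and $M:=\bigcup_jK_j\cong\mathbb R^{q+1}\times\mathbb S^n$, with the warped product metric $g$. Let $r$ be the distance from the fibre over the centre of $B_1$.

**Proposition 3.4.** *If $R_1$ is large, then $g$ is complete and satisfies (1.1), with $\mathrm{Ric}\geqslant c(1+r)^{-2}$. We have $r\leqslant CR_j$ on $K_j$ and $r\geqslant cR_j$ outside $K_j$. For fixed $\varepsilon>0$, the set $K_j$ is covered by the $\varepsilon$-neighbourhoods of $O(R_j^2)$ orbits.*

**Proof.** Assign to each point a scale $\Lambda\geqslant R_1$: it is $t$ in a lens, $T$ in a junction, and the size in a cap. After rescaling by $\Lambda^{-1}$, the pair is uniformly nondegenerate and $\mathsf C^\infty$-bounded in a chart of fixed size around the point. For lenses this follows from (3.1), and the other pieces are fixed. Hence

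$$\mathrm{Ric}^f\geqslant c\Lambda^{-2},\qquad f\asymp\Lambda^\gamma,\qquad|\mathbf df|\leqslant C\Lambda^{\gamma-1},\qquad|\Delta_bf/f|\leqslant C\Lambda^{-2},$$

with constants independent of $R_1$. For large $R_1$, (2.2) gives $\mathrm{Ric}\geqslant c\Lambda^{-2}$. Also, $\Lambda^{-2\gamma}g$ has uniformly bounded geometry on a ball of fixed radius around the point.

The $j$th step adds distances $O(R_{j+1})$. Any path from $K_j$ to the rest of the manifold beyond the first lens must cross that lens, whose length is comparable to $R_{j+1}$. This proves the bounds on $r$ and completeness. It also gives $c(1+r)^\gamma\leqslant\Lambda\leqslant C(1+r)$, and so (1.1).

Finally, in a cap or junction every orbit meets a fixed $2$-plane of $\mathbb R^{q+1}$. The orbit space of a slice of a lens is an interval of length $\pi\alpha t$. This gives the covering bound. ■

### 3.3 Two closed models

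For the rest of this section, fix a sector and a number $E_0\geqslant1$. All forms lie in this sector, and $0<E<E_0$. Constants may depend on $m$, $\gamma$, $p$, $E_0$ and the sector, but not on $j$ or $E$. We take $j$ large, and write $R=R_j$ and $H:=-\Delta_g$.

Let $\rho(t):=T\rho_1(t/T)$, and replace $\mu(t)$ by $\mu(\min(t,T-t))$. Let $X$ be the closed manifold made of $K_j$, the cylinder $[R,T-L]\times\mathbb S^q\times\mathbb S^n$ with the metric

$$\mathrm dt^2+\rho^2\mathrm e^{2w}g_{\mathbb S^q}+\rho^{2\gamma}g_{\mathbb S^n},$$

and the warped product over a cap of size $L$. By Lemma 3.2, the complement in $X$ of

$$\mathcal B_0:=\{\min(t,T-t)\geqslant2t_0T,\ \tilde\vartheta\leqslant\pi-2\vartheta_0\}$$

embeds isometrically and equivariantly into $K_{j+1}$. The embedding is the identity on $K_j$.

Let $X_0$ be the same manifold with $w$ replaced by $0$, and let $H_0:=-\Delta_{X_0}$. Both $X$ and $X_0$ have bounded geometry uniformly in $j$. Extend $t$ to the cap by arc length, and regard $K_j$ as $\{t\leqslant R\}$.

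On each slice we write a form as $\omega_1+\mathrm dt\wedge\omega_2$, with forms $\omega_i$ on $\mathbb S^q\times\mathbb S^n$. Acting on the $\omega_i$, define

$$\Pi_\ell:=1_{[0,\ell^2]}(-\Delta_{\mathbb S^q}),\qquad\Pi_\ell^\perp:=1-\Pi_\ell,\qquad\|\omega\|_s:=\|(1-\Delta_{\mathbb S^q})^{s/2}\omega\|_{\mathsf L^2(L\leqslant t\leqslant T-L)} .$$

The group $\mathrm{SO}(q+1)$ acts isometrically on $\{t>R\}\subset X_0$, and $\Pi_\ell$ is a sum of its isotypic projections. So $\Pi_\ell$ commutes with $H_0$ there.

Let $\mathsf N_1$ and $\mathsf N_2$ count the degree along $\mathbb S^q$ and $\mathbb S^n$. Multiplication by $U:=\mathrm e^{(q/2-\mathsf N_1)w}$, extended by the identity, maps forms on $X$ to forms on $X_0$. It preserves the $\mathsf L^2$-norm over every measurable set.

**Lemma 3.5.** *We have $U(-\Delta_X)U^{-1}=H_0+W$, where $W$ is supported in $\{L\leqslant t\leqslant T-L\}$. For $s=0$, and for each positive integer $s$ with $s+2<q/2$,*

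$$\|W\omega\|_s\leqslant CT^{-7/4}\|\omega\|_{s+2}. \tag{3.3}$$

**Proof.** **1°** Put $v=\log\rho+w$, $f=\rho^\gamma$ and $\Theta=(q/2-\mathsf N_1)v+(n/2-\mathsf N_2)\log f$. On the cylinder, $\mathrm e^\Theta$ is unitary onto the $\mathsf L^2$-forms of the unwarped product metric. Let $\mathbf d_1,\mathbf d_2$ be the exterior derivatives of the two spheres, and let $\epsilon=\mathrm dt\wedge$. Then

$$\mathrm e^\Theta\mathbf d\,\mathrm e^{-\Theta}=\epsilon(\partial_t-\Theta')+\tilde{\mathbf d},\qquad\tilde{\mathbf d}=\mathrm e^{-v}\big(\mathbf d_1-\mathbf d_1w\wedge(q/2-\mathsf N_1)\big)+f^{-1}\mathbf d_2 .$$

Thus $\mathbf D$ becomes $\mathsf c\,\partial_t+A$, where $\mathsf c=\epsilon-\epsilon^*$ and $A=\tilde{\mathbf d}+\tilde{\mathbf d}^*-(\epsilon+\epsilon^*)\Theta'$. Since $\mathsf c^2=-1$ and $\mathsf cA=-A\mathsf c$, its square is $-\partial_t^2+\mathsf cA'+A^2$. If $A_0$ corresponds to $w=0$, then

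$$W=\mathsf c(A-A_0)'+A^2-A_0^2 .$$

In particular, $W$ contains no derivative in $t$.

**2°** Let $\nabla$ now denote the connection of the unit sphere $\mathbb S^q$. We have $J\asymp\mathrm e^\mu(\vartheta+\mathrm e^{-\mu})^2$ and $J\leqslant R^{10}$. With $\vartheta_*:=\vartheta+R^{-10}$, the formula for $J$ gives

$$|\nabla^i\partial_\mu^lJ|\leqslant C_{i,l}\,\vartheta_*^{-i}J .$$

On the support of $W$ we have $\rho\geqslant cL$, and $|\rho^{(i)}/\rho|+|\mu^{(i)}|\leqslant CL^{-i}$ for $i=1,2$. The operators $\mathbf d_2,\mathbf d_2^*$ act on a fixed finite-dimensional space. Consequently

$$W=\sum_{i=0}^2a_i\nabla^i,\qquad|\nabla^la_i|\leqslant C_lR^{20}L^{-2\gamma}\vartheta_*^{\,i-2-l}.$$

For $s=0$ we use $\vartheta_*^{-2}\leqslant R^{20}$. For $s>0$ we use Hardy's inequality $\|\vartheta^{-l}\omega\|_{\mathsf L^2(\mathbb S^q)}\leqslant C\|\omega\|_{\mathsf H^l(\mathbb S^q)}$, valid for $0\leqslant l<q/2$. In both cases the norm in (3.3) is at most $CR^{40}T^{-2\gamma^2}$. This is at most $CT^{-7/4}$, because $p\geqslant1000$ and $2\gamma^2>1.8$. ■

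Next we invert $H_0-E$ on low angular frequencies. For $R^2\leqslant\ell\leqslant R^3$, set

$$a:=32E_0,\qquad\mathsf Q:=1_{\{t>2R\}}\Pi_\ell^\perp,\qquad H_\ell:=H_0+a\mathsf Q .$$

**Lemma 3.6.** *The operator $H_\ell$ has at most $CT\ell$ eigenvalues in $[0,2E_0]$. Hence*

$$Z_{j,\ell}:=\{E\in(0,E_0):\mathrm{dist}(E,\sigma(H_\ell))<(TR^4)^{-1}\}$$

*has Lebesgue measure at most $C/R$.*

**Proof.** Let $\mathsf E=1_{[0,a]}(H_0)$. A normalised eigenform $u$ of $H_\ell$ with eigenvalue at most $2E_0$ satisfies $\|\mathsf Qu\|\leqslant1/4$ and $\|(1-\mathsf E)u\|\leqslant1/4$. So $\|(1-\mathsf Q)\mathsf Eu\|\geqslant1/2$, and the number of these eigenvalues is at most $4\|(1-\mathsf Q)\mathsf E\|_{\mathrm{HS}}^2$.

The region $\{t\leqslant2R\}$ contributes $O(R^2)$ to this quantity, by Lemma 2.1 and the covering argument of Proposition 3.4.

On a slice, $\Pi_\ell$ has rank $O(\ell)$ in our sector. This is Lemma 2.1 for the product of $\mathbb S^n$ with a $q$-sphere of radius $\ell$. Slices have uniformly bounded area in unit balls, so by (2.1) restriction to a slice is uniformly bounded from $\operatorname{ran}\mathsf E$ to $\mathsf L^2$ of the slice. Integrating in $t$, the region $\{t>2R\}$ contributes $O(T\ell)$. ■

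**Lemma 3.7.** *Let $E\notin\sigma(H_\ell)$, let $\Pi_\ell^\perp\varphi=0$ on $\{t>R\}$, and put $v=(H_\ell-E)^{-1}\varphi$. Then there is $u\in\operatorname{dom}H_0$ with*

$$\mathsf Qu=0,\qquad\|u\|\leqslant\|v\|,\qquad\|(H_0-E)u-\varphi\|\leqslant C\mathrm e^{-R/4}\|v\| .$$

**Proof.** Let $\omega=\Pi_\ell^\perp\omega$ be an $\mathsf H^1$-form supported in $\{t\geqslant R\}$. On each slice with $R<t<2R$ we have $\|\nabla\omega\|\geqslant c(\ell-C)R^{-1}\|\omega\|$, which exceeds $\sqrt a\,\|\omega\|$ for large $j$. The Weitzenböck term has norm at most $1$ on $\{t\geqslant R\}$ for large $j$. So the quadratic form of $H_\ell-E$ at $\omega$ is at least

$$(a-1-E_0)\|\omega\|^2\geqslant4\|\omega\|^2 .$$

The form $v_>:=\Pi_\ell^\perp v$ solves $(H_\ell-E)v_>=0$ on $\{t>R\}$. Take $\omega=\chi v_>$ with $\chi=\mathrm e^{\min(t-R,R)}-1$. By integration by parts, the quadratic form equals $\|\chi'v_>\|^2$. Since $|\chi'|\leqslant\chi+1$, we get $2\|\chi v_>\|\leqslant\|\chi v_>\|+\|v\|$. Therefore

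$$\|v_>\|_{\mathsf L^2(t\geqslant5R/4)}\leqslant2\mathrm e^{-R/4}\|v\| .$$

Let $\xi(t)$ be a cut-off rising from $0$ at $3R/2$ to $1$ at $7R/4$, and put $u=v-\xi v_>$. Then $\mathsf Qu=0$, $\|u\|\leqslant\|v\|$ and

$$(H_0-E)u=(H_\ell-E)u=\varphi-[H_0,\xi]v_> .$$

The commutator is estimated by (2.1). ■

The last lemma takes us back to $M$. This is where the lens is used.

**Lemma 3.8.** *Let $u\in\operatorname{dom}H_0$ with $\mathsf Qu=0$, and let $\varphi\in\mathsf L^2$ be supported in $K_j$. Then there is $\hat u\in\operatorname{dom}H$, supported in $K_{j+1}$, with $\|\hat u\|\leqslant\|u\|$ and*

$$\|(H-E)\hat u-\varphi\|\leqslant C\|(H_0+W-E)u-\varphi\|+CT^{-1}(\ell R^{-10})^{q/2}\|u\| .$$

**Proof.** Let $\mathcal B:=\{\min(t,T-t)>t_0T,\ \tilde\vartheta<\pi-\vartheta_0\}$. By rescaling a fixed function, choose an invariant $0\leqslant\chi\leqslant1$ on $X$ which vanishes near $\mathcal B_0$, satisfies $|\nabla^i\chi|\leqslant C_iT^{-i}$, and is such that the $1$-neighbourhood of $\operatorname{supp}(1-\chi)$ lies in $\mathcal B$.

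Regard $\hat u:=\chi U^{-1}u$ as a form on $M$. Since $\varphi=0$ on $\mathcal B$, (2.1) gives

$$\|[\Delta_X,\chi]U^{-1}u\|\leqslant CT^{-1}\big(\|u\|_{\mathsf L^2(\mathcal B)}+\|(H_0+W-E)u-\varphi\|\big).$$

On $\mathcal B$ we have $\mu=\mu_*$, so $\vartheta\leqslant CR^{-10}$. By homogeneity and Weyl's law, the kernel of $\Pi_\ell$ on $\mathbb S^q$ is $O(\ell^q)$ on the diagonal. Applying this on each slice, we obtain $\|u\|_{\mathsf L^2(\mathcal B)}\leqslant C(\ell R^{-10})^{q/2}\|u\|$. ■

## 4 Main results

Let $(M,g)$ be the manifold of Proposition 3.4.

**Theorem 4.1.** *For every $m\geqslant5$ and $0\leqslant k\leqslant m$, we have $\sigma(-\Delta_g^{(k)})=[0,\infty)$ and $\sigma_{\mathrm{ac}}(-\Delta_g^{(k)})=\emptyset$.*

To obtain pure point spectrum we perturb conformally. By bounded geometry there is a smooth function $\tilde r$ with $r\leqslant\tilde r\leqslant r+C$ and bounded derivatives of every positive order [Shu92]. By averaging we take it $G$-invariant. For $0<\varepsilon\leqslant1/8$ put

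$$\phi:=\sum_{l\geqslant1}\tau_l\,\mathrm e^{-\tilde r/l},\qquad h:=\mathrm e^{2\phi}g,$$

where the $\tau_l$ are independent and uniformly distributed in $[0,\varepsilon\mathrm e^{-l}]$. Since $l/2+r/l\geqslant\sqrt r$, we have

$$|\nabla^i\phi|\leqslant C_i\,\varepsilon\,\mathrm e^{-\sqrt r}\qquad(i\geqslant0). \tag{4.1}$$

By Proposition 3.4, we may fix $\varepsilon$ so small that every such $h$ is complete and satisfies (1.1).

**Theorem 4.2.** *Assume that $q>128p^3+4$. Then, almost surely, $-\Delta_h^{(k)}$ has an orthonormal basis of eigenforms for every $0\leqslant k\leqslant m$, and its eigenvalues are dense in $[0,\infty)$.*

As $p$ depends only on $\gamma$ and $q\geqslant(m-1)/2$, these two theorems give the main result.

## 5 Proof of the main results

By (1.1), both $(M,g)$ and $(M,h)$ contain arbitrarily large balls which are arbitrarily $\mathsf C^2$-close to Euclidean ones. Transplanting Euclidean Weyl sequences shows that the spectrum is $[0,\infty)$ in each degree, cf. [CL18]. It remains to determine the spectral type.

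**Proof of Theorem 4.1.** Fix $E_0$ and a compactly supported unit vector $\varphi$ in a sector. For large $j$, take $\ell=R^2$ and $v=(H_\ell-E)^{-1}\varphi$. By the spectral theorem,

$$\int_{(0,E_0)\setminus Z_{j,\ell}}\|v\|^2\,\mathrm dE\leqslant2TR^4 .$$

So $\|v\|^2\leqslant TR^5$ outside a set of energies of measure $O(1/R)$.

Put $\eta=T^{-1}R^{-8}$. Since $q\geqslant2$, Lemmas 3.5, 3.7 and 3.8 give $\hat u$ with $\|\hat u\|\leqslant\|v\|$ and

$$\|(H-E)\hat u-\varphi\|\leqslant C\big(\mathrm e^{-R/4}+T^{-7/4}R^4+T^{-1}R^{-8}\big)\|v\|\leqslant C\eta\|v\| .$$

Hence $\|(H-E-i\eta)^{-1}\varphi\|\leqslant C\|v\|$, and

$$\operatorname{Im}\langle\varphi,(H-E-i\eta)^{-1}\varphi\rangle=\eta\|(H-E-i\eta)^{-1}\varphi\|^2\leqslant CR^{-3}.$$

By the Borel–Cantelli lemma, for almost every $E<E_0$ this holds for all large $j$. As $\eta\searrow0$, the left-hand side converges almost everywhere to $\pi$ times the absolutely continuous density of the spectral measure of $\varphi$. This density therefore vanishes. Such vectors $\varphi$ span a dense subspace, and $E_0$ is arbitrary. ■

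From now on assume $q>128p^3+4$. Then the error can be made much smaller.

**Proposition 5.1.** *There is a Lebesgue null set $Z\subset(0,\infty)$ with the following property. For each positive $E\notin Z$ and each sector there is $j_0$ such that, for all $j\geqslant j_0$ and all $\varphi\in\mathsf L^2$ in the sector supported in $K_j$, there is $\hat u\in\operatorname{dom}H$ in the sector, supported in $K_{j+1}$, with*

$$\|\hat u\|\leqslant R_{j+1}^2\|\varphi\|,\qquad\|(H-E)\hat u-\varphi\|\leqslant R_{j+1}^{-3p}\|\varphi\| . \tag{5.1}$$

**Proof.** By countability it suffices to treat one sector and $E<E_0$. Set

$$N:=8p,\qquad s:=pN^2=64p^3,\qquad\ell_i:=R^{2+i/N}\quad(0\leqslant i\leqslant N).$$

Then $s+2<q/2$. By Lemma 3.6 and Borel–Cantelli, almost every $E$ lies outside $\bigcup_iZ_{j,\ell_i}$ for all large $j$. Fix such an $E$, and let $\|\varphi\|=1$.

Starting with $\varphi_0=\varphi$, let $u_i$ be the form given by Lemma 3.7 for $\varphi_i$ and $\ell_i$, and put

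$$\varphi_{i+1}:=-\Pi_{\ell_{i+1}}Wu_i\qquad(0\leqslant i<N).$$

We have $\|u_i\|\leqslant TR^4\|\varphi_i\|$. On the support of $W$, the form $u_i$ has angular frequencies at most $\ell_i\leqslant R^3$. So for large $j$, the two cases of (3.3) give

$$\begin{aligned}\|\varphi_{i+1}\|&\leqslant CT^{-3/4}R^{10}\|\varphi_i\|\leqslant T^{-1/2}\|\varphi_i\|,\\ \|\Pi_{\ell_{i+1}}^\perp Wu_i\|&\leqslant C(\ell_i/\ell_{i+1})^s\,T^{-3/4}R^{10}\|\varphi_i\|\leqslant T^{-N}\|\varphi_i\| .\end{aligned}$$

The sum $u=\sum_{i<N}u_i$ satisfies $\|u\|\leqslant2TR^4$ and

$$(H_0+W-E)u-\varphi=-\varphi_N+\sum_{i<N}\Big((H_0-E)u_i-\varphi_i+\Pi_{\ell_{i+1}}^\perp Wu_i\Big).$$

The right-hand side has norm $O(T^{-4p})$.

Now apply Lemma 3.8 with $\ell=R^3$. The additional error is $O(R^{4-7q/2})$, which is also $O(T^{-4p})$. Since $R_{j+1}=C_0T$, (5.1) follows for large $j$. ■

**Lemma 5.2.** *Let $\lambda>0$ and $\lambda^2\notin Z$. Let $\psi\in\mathsf L^2_{\mathrm{loc}}$ lie in a sector and solve $(\mathbf D_g-\lambda)\psi=\varphi$, where*

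$$\|\psi\|_{\mathsf L^2(K_j)}=O(R_j^2),\qquad\|\varphi\|_{\mathsf L^2(K_j\setminus K_{j-1})}=O(R_j^{-3p}).$$

*Then $\psi\in\mathsf L^2$.*

**Proof.** Let $E=\lambda^2$.

**1°** We first solve $(H-E)u=\varphi$ in $\mathsf L^2$. Put $\varphi_{j_0}=1_{K_{j_0}}\varphi$. Given $\varphi_j$ supported in $K_j$, let $u_j$ be the form provided by Proposition 5.1, and set

$$e_j:=(H-E)u_j-\varphi_j,\qquad\varphi_{j+1}:=1_{K_{j+1}\setminus K_j}\varphi-e_j .$$

Then $\|\varphi_{j+1}\|\leqslant(C+\|\varphi_j\|)R_{j+1}^{-3p}$. Hence $\|\varphi_j\|=O(R_j^{-3p})$ and $\|u_j\|=O(R_j^{-p})$, so $u=\sum_ju_j$ converges. Moreover,

$$(H-E)\sum_{i=j_0}^ju_i=1_{K_j}\varphi+e_j\longrightarrow\varphi .$$

As $H$ is closed, $u\in\operatorname{dom}H$ and $(H-E)u=\varphi$.

**2°** The form $\psi_1:=\psi-(\mathbf D_g+\lambda)u$ is annihilated by $\mathbf D_g-\lambda$. So it is smooth and $(H-E)\psi_1=0$. It also satisfies $\|\psi_1\|_{\mathsf L^2(K_j)}=O(R_j^2)$.

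Apply Proposition 5.1 to a compactly supported $\omega$ in the sector. Integration by parts gives

$$|\langle\psi_1,\omega\rangle|=|\langle\psi_1,\omega-(H-E)\hat u\rangle|\leqslant CR_{j+1}^{2-3p}\|\omega\|\longrightarrow0 .$$

Thus $\psi_1=0$, and $\psi=(\mathbf D_g+\lambda)u\in\mathsf L^2$. ■

**Proof of Theorem 4.2.** By (A.1), $\mathbf D_h$ is unitarily equivalent to

$$\mathbf D_\phi=\mathrm e^{-\phi/2}\big(\mathbf D_g+\mathsf b(\mathbf d\phi)\big)\mathrm e^{-\phi/2}.$$

**1°** Let $Z'\subset(0,\infty)$ be a Borel null set containing all $\lambda>0$ with $\lambda^2\in Z$. It does not depend on $\phi$. Apply Lemma A.1 with $\theta=\mathrm e^{-\tilde r/l}$ to the variable $\tau_l$, keeping the other variables fixed. The operator $\mathbf D_\phi$ depends continuously on $(\tau_l)$ in the resolvent sense, so its spectral projections are weakly measurable. By Fubini's theorem, almost surely $1_{Z'\cap(C/l,\infty)}(\mathbf D_\phi)=0$ for all $l$. Hence

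$$1_{Z'}(\mathbf D_\phi)=0\qquad\text{almost surely.} \tag{5.2}$$

**2°** Fix $\phi$ satisfying (5.2), and fix a sector. Let $\mathsf w$ be the function equal to $R_j^2$ on $K_j\setminus K_{j-1}$, where $K_0=\emptyset$. By Lemma 2.1 for $h$ and Proposition 3.4, $\mathsf w^{-1}1_I(\mathbf D_\phi)$ is Hilbert–Schmidt on the sector for each bounded interval $I$.

Under this condition the eigenfunction expansion theorem [PSW89] applies. It states that, for spectrally almost every $\lambda$, the equation $\mathbf D_\phi\psi=\lambda\psi$ has a nonzero distributional solution in the sector with $\mathsf w^{-1}\psi\in\mathsf L^2$. For such a solution, $\tilde\psi:=\mathrm e^{-\phi/2}\psi$ satisfies

$$(\mathbf D_g-\lambda)\tilde\psi=\big(\lambda(\mathrm e^\phi-1)-\mathsf b(\mathbf d\phi)\big)\tilde\psi .$$

By (4.1), the norm of the right-hand side on $K_j\setminus K_{j-1}$ is at most $CR_j^2\exp(-c\sqrt{R_{j-1}})$, which is $O(R_j^{-3p})$. If $\lambda>0$ and $\lambda\notin Z'$, Lemma 5.2 shows that $\psi\in\mathsf L^2$. So $\lambda$ is an eigenvalue.

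**3°** By (5.2), the spectral measure of $\mathbf D_\phi$ on $(0,\infty)$ is thus carried by its countably many eigenvalues. The same holds on $(-\infty,0)$, because $\mathbf D_\phi$ anticommutes with the parity of the degree. The remaining point $0$ carries no continuous spectral mass.

Summing over the sectors, $\mathbf D_h$ has pure point spectrum. Hence so have $-\Delta_h=\mathbf D_h^2$ and its direct summands $-\Delta_h^{(k)}$. Their eigenvalues are dense in their spectrum $[0,\infty)$. ■

## 6 Applications

### 6.1 Localisation of waves

Since $\mathrm{Ric}_h>0$, the heat kernel on functions obeys the two-sided Gaussian bounds of Li & Yau [LY86]. Heat therefore spreads at the usual rate, whereas waves do not escape at all.

**Corollary 6.1.** *Let $h$ satisfy the conclusion of Theorem 4.2, and let $\mathsf U_t$ be $\mathrm e^{it\Delta_h}$ or $\mathrm e^{it\mathbf D_h}$. Then every square-integrable form $\psi$ satisfies*

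$$\lim_{R\to\infty}\ \sup_{t\in\mathbb R}\|1_{\{r>R\}}\mathsf U_t\psi\|=0 .$$

**Proof.** This is clear for finite sums of eigenforms. These are dense, and $\mathsf U_t$ is unitary. ■

Every open energy interval in $(0,\infty)$ contains an eigenvalue. So local energy decay and global-in-time dispersive estimates fail in every frequency window.

### 6.2 Wave operators

**Corollary 6.2.** *Let $g$ be as in Theorem 4.1, let $g'$ be any complete metric on $M$, and let $I$ be any bounded identification operator. If a wave operator $W_\pm(\Delta_g^{(k)},\Delta_{g'}^{(k)},I)$ exists, then it is zero.*

**Proof.** By the intertwining property, its range lies in the absolutely continuous subspace of $\Delta_g^{(k)}$. ■

**Remark 6.3.** The dimension threshold in Theorem 4.2 is very large, and we have not tried to optimise it. Below it we do not decide whether the singular spectrum is continuous. The construction does not cover $m\leqslant4$.

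## A Spectral averaging

We adapt the argument of [SW86; CH94] to conformal perturbations of $\mathbf D$. Let $(M,g)$ be complete, let $\mathsf N$ be the degree operator, and let $\phi$ be smooth with $\phi$ and $\mathbf d\phi$ bounded.

Multiplication by $\mathrm e^{(m/2-\mathsf N)\phi}$ is unitary from the $\mathsf L^2$-forms of $\mathrm e^{2\phi}g$ to those of $g$. It transforms $\mathbf d$ into $\mathrm e^{-\phi/2}\big(\mathbf d-\mathbf d\phi\wedge(\frac{m-1}2-\mathsf N)\big)\mathrm e^{-\phi/2}$. So it transforms $\mathbf D_{\mathrm e^{2\phi}g}$ into

$$\mathbf D_\phi:=\mathrm e^{-\phi/2}\big(\mathbf D_g+\mathsf b(\mathbf d\phi)\big)\mathrm e^{-\phi/2}, \tag{A.1}$$

where $\mathsf b(\xi)$ is a symmetric endomorphism, linear in $\xi$, with $|\mathsf b(\xi)|\leqslant m|\xi|$.

**Lemma A.1.** *Let $\phi_0\geqslant0$ be smooth with $\phi_0$ and $\mathbf d\phi_0$ bounded. Let $\theta$ be smooth with $0<\theta\leqslant1$ and $|\mathbf d\theta|\leqslant\kappa\theta$, where $\kappa>0$. If $Z\subset(4m\kappa,\infty)$ is a Borel null set, then $1_Z(\mathbf D_{\phi_0+\tau\theta})=0$ for almost every $\tau\in[0,1/8]$.*

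**Proof.** Let $|z|\geqslant4m\kappa$ and $0<\arg z<1/4$. For $\tau$ in the half-disc $\{|\tau|\leqslant1/4,\ \operatorname{Im}\tau\geqslant0\}$, put

$$\mathcal A(\tau):=\mathbf D_g+\mathsf b(\mathbf d\phi_0)+\tau\,\mathsf b(\mathbf d\theta)-z\,\mathrm e^{\phi_0+\tau\theta}.$$

We have $\operatorname{Im}(z\mathrm e^{\phi_0+\tau\theta})\geqslant\frac12|z|(\arg z+\theta\operatorname{Im}\tau)$. Hence

$$-\operatorname{Im}\mathcal A(\tau)\geqslant m\kappa(\arg z+\theta\operatorname{Im}\tau).$$

Thus $\mathcal A(\tau)$ is invertible. For $\omega\in\mathsf L^2$, the function

$$\tau\longmapsto\operatorname{Im}\langle\theta^{1/2}\omega,\mathcal A(\tau)^{-1}\theta^{1/2}\omega\rangle$$

is nonnegative, harmonic in the half-disc, and continuous up to its boundary.

With $x=\mathcal A(\tau)^{-1}\theta^{1/2}\omega$, the value of this function lies between $m\kappa\operatorname{Im}\tau\,\|\theta^{1/2}x\|^2$ and $\|\omega\|\,\|\theta^{1/2}x\|$. So at $\tau=i/8$ it is at most $8\|\omega\|^2/(m\kappa)$. The harmonic measure of the point $i/8$ has a density bounded below on $[0,1/8]$. Writing $\omega_\tau=\mathrm e^{-(\phi_0+\tau\theta)/2}\theta^{1/2}\omega$, we obtain

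$$\int_0^{1/8}\operatorname{Im}\langle\omega_\tau,(\mathbf D_{\phi_0+\tau\theta}-z)^{-1}\omega_\tau\rangle\,\mathrm d\tau\leqslant\frac{C}{m\kappa}\|\omega\|^2$$

uniformly in $z$.

The averaged spectral measure is therefore absolutely continuous on $(4m\kappa,\infty)$. Hence $1_Z(\mathbf D_{\phi_0+\tau\theta})\omega_\tau=0$ for almost every $\tau$. When $\omega$ runs through a countable dense set, the $\omega_\tau$ are dense for each $\tau$. ■
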